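\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Afr}{\mathcal{A}^{\mathrm{fr}}}
\newcommand{\oA}{\overline{\mathcal{A}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

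\begin{document}
\title[Torsion of chord diagrams and Kontsevich's theorem]{Torsion of chord diagrams and failure of Kontsevich's theorem for knots over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The natural map from chord diagrams on a circle, modulo the one-term and four-term relations, onto the graded quotients of the Vassiliev filtration of knots is not injective over the integers.
In fact, in every sufficiently large degree there is a weight system modulo~$3$ which comes from no Vassiliev invariant of knots.
The proof is based on a construction of elements of order~$3$ in the group of chord diagrams, which was conjectured to be torsion free.
\end{abstract}

\maketitle

\section{Introduction}
Around 1990, V.~A.~Vassiliev~\cite{V} and M.~N.~Gusarov~\cite{Gu} discovered the knot invariants now called {\em Vassiliev invariants}.
Let $\K$ be the monoid of oriented knots in $S^3$.
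A singular knot is regarded as an element of $\Z\K$ by replacing each double point with the difference of a positive and a negative crossing.
Let $\F_n\subset\Z\K$ be the span of the singular knots with $n$ double points.
An invariant with values in an abelian group has {\em degree $\leq n$} if it vanishes on $\F_{n+1}$.

Let $\A_n$ be the abelian group generated by chord diagrams with $n$ chords on an oriented circle, subject to the one-term (1T) and four-term (4T) relations.
Realizing chords by double points gives a surjection
\[
\phi_n:\A_n\longrightarrow\F_n/\F_{n+1}.
\]
A homomorphism from $\A_n$ to an abelian group is called a {\em weight system}, and it is said to {\em integrate} if it equals $v\circ\phi_n$ for some invariant $v$ of degree $\leq n$.
M.~Kontsevich~\cite{K93} proved that every rational weight system integrates; in other words, the kernel of $\phi_n$ is finite.
Whether $\phi_n$ is injective is a question going back to Vassiliev, see~\cite{BS,S}.
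A positive answer would follow from the conjecture that $\A_n$ is torsion free, see~\cite[Section 2.1]{O}.

The closest earlier result concerns $2$-component string links.
For these, I.~Dogolazky and J.~Kneissler found a combination of chord diagrams of degree~$5$ which has order~$2$, and T.~Stanford showed by computer that it lies in the kernel of the corresponding map~\cite{S}.
For knots, P.~Boavida de Brito and G.~Horel~\cite{BH} proved a $p$-local version of Kontsevich's theorem for additive invariants of degree $\leq p+1$.
A.~Marino and P.~Salvatore~\cite{MS} found a nonzero higher differential in the mod~$2$ Sinha spectral sequence of the space of knots, but it lies outside the part that describes knot invariants.
We settle the question for knots as follows.

\begin{theorem}\label{th-main}
For every $n\geq4000$, the map $\phi_n$ is not injective.
More precisely, its kernel contains an element which is not divisible by~$3$ in $\A_n$.
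\end{theorem}

\noindent
Thus the 1T and 4T relations are not a complete set of relations for $\F_n/\F_{n+1}$.
In terms of invariants, the theorem takes the following form.

\begin{corollary}\label{cor-weight}
For every $n\geq4000$, there is a weight system $\A_n\to\Z/3$ which does not integrate, even if the invariant is allowed to take values in a larger abelian group.
\end{corollary}

The main step is to disprove the conjecture on torsion.
The connected sum makes $\A=\bigoplus_n\A_n$ a commutative ring.
Let $\A^I_n$ be the quotient of $\A_n$ by the {\em decomposable} elements, i.e.\ the sums of products of elements of lower degree.

\begin{theorem}\label{th-torsion}
The group $\A_n$ has a direct summand $\Z/3$ for every $n\geq219$.
The group $\A^I_n$ has a direct summand $\Z/3$ for infinitely many $n$, the least of which is at most~$217$.
\end{theorem}

\noindent
The torsion elements are given by a formula (Proposition~\ref{prop-torsion}).
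They are coefficients of a closed $1$-form built from the Hamiltonians of the Gaudin model, and they are detected by an $11$-dimensional Lie algebra of characteristic~$3$.
We have not tried to optimize the bounds on the degree, and we obtain no torsion at other primes.

In their study of string links up to $2n$-moves and link-homotopy, H.~A.~Miyazawa, K.~Wada and A.~Yasuhara~\cite{MWY} recall the open question whether the groups of $C_k$-equivalence classes of string links contain torsion.
Clasper surgery defines a homomorphism $\Phi_k$ from $\A^I_k$ to the group of $C_{k+1}$-equivalence classes of knots, whose kernel is finite~\cite{H,CT}.
We do not decide the question, but we show that a negative answer to it is incompatible with the injectivity of $\Phi_k$.

\begin{corollary}\label{cor-Ck}
For infinitely many $k$, the least of which is at most $217$, at least one of the following holds.
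\begin{enumerate}
\item The map $\Phi_k$ is not injective.
\item For every $m\geq1$, the group of $C_{k+1}$-equivalence classes of $m$-component string links has an element of order~$3$.
\end{enumerate}
\end{corollary}

\section{Preliminaries}
This section fixes notation and collects known facts on chord diagrams.
General references are~\cite{BN,CDM}.

\subsection{Chord diagrams and Jacobi diagrams}
Let $\Afr$ be the graded ring of chord diagrams on a circle over $\Z$, modulo the 4T relation only.
Then $\A=\Afr/(\Theta)$, where $\Theta$ is the diagram with one chord.
Both $\Afr$ and $\A$ are connected commutative graded Hopf algebras.
The connected sum of knots satisfies $\F_k\F_l\subset\F_{k+l}$, and $\bigoplus_n\phi_n$ is a ring homomorphism.
We have $\A_n\otimes\Q\neq0$, and hence $\A_n\otimes\FF_3\neq0$, for all $n\geq2$.

A {\em Jacobi diagram} is a vertex-oriented uni-trivalent graph whose univalent vertices lie on an oriented circle, the {\em Wilson loop}, and each of whose components has a univalent vertex.
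The group of Jacobi diagrams modulo the STU relation is isomorphic to $\Afr$, and the AS and IHX relations hold in it~\cite[Theorem 6]{BN}.
(The proof involves no division, and is valid over $\Z$.)
A Jacobi diagram whose graph is connected is a primitive element of $\Afr$.

We also need the following theorem of V.~Turchin.

\begin{theorem}[\cite{T}]\label{th-Turchin}
For any field $\FF$, the graded algebra $\A\otimes\FF$ is a polynomial algebra.
\end{theorem}

\noindent
In particular, $\oA=\A\otimes\FF_3$ is a unique factorization domain.

\subsection{Horizontal chord diagrams}
Let $\mathcal{U}$ be the ring with generators $t_{ij}=t_{ji}$ $(0\leq i<j\leq3)$ and relations
\begin{equation}\label{eq-4T}
[t_{ij},t_{kl}]=0,\qquad [t_{ij},t_{ik}+t_{jk}]=0,
\end{equation}
where $i,j,k,l$ are distinct.
A word $w$ in the generators is a diagram of horizontal chords on four vertical strands.
Close each strand to a circle.
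We take the $0$th circle as the Wilson loop, and regard the other three circles as parts of a uni-trivalent graph.
The endpoints of chords on them become trivalent vertices, oriented by the same rule as the points on the Wilson loop.
If every component of the graph meets the Wilson loop, we get a Jacobi diagram $\tau(w)\in\Afr$, whose degree is the length of $w$.
Otherwise we put $\tau(w)=0$.

\begin{lemma}\label{lem-trace}
The assignment $\tau$ induces an additive map $\mathcal{U}\to\Afr$ such that $\tau(ab)=\tau(ba)$ for all $a,b\in\mathcal{U}$.
\end{lemma}

\begin{proof}
The closed diagram is unchanged by a cyclic permutation of $w$ and by the first relation in~(\ref{eq-4T}).
The four terms of the second relation all join the circles $i,j,k$ to each other, so either all or none of them have a component missing the Wilson loop.
If none has, we apply the STU or IHX relation along the $i$th circle to $[t_{ij},t_{ik}]$, and along the $j$th circle to $[t_{ij},t_{jk}]$.
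This gives a tripod joining the three circles, with opposite signs in the two cases.
\end{proof}

\subsection{Weight systems from Lie algebras}
Let $\g$ be a finite-dimensional Lie algebra over any field, with a nondegenerate invariant symmetric bilinear form, and let $t\in\g\otimes\g$ be the tensor dual to the form.
Placing $t$ on each chord and multiplying along the circle defines an additive map
\[
W_\g:\Afr\longrightarrow U(\g)
\]
to the universal enveloping algebra~\cite{K93}, \cite[Chapter 6]{CDM}.
On a Jacobi diagram it is computed by placing the bracket at each trivalent vertex.
Hence, if every component of the graph of a word $w$ meets the Wilson loop, then
\begin{equation}\label{eq-W}
W_\g(\tau(w))=(\mathrm{id}\otimes\tr)(w).
\end{equation}
On the right-hand side, $w$ is evaluated in $U(\g)\otimes\mathrm{End}(\g^{\otimes3})$ by sending $t_{ij}$ to the tensor $t$ in the factors $i$ and $j$, with the adjoint action in the factors $1,2,3$.

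\section{Gaudin elements and torsion}
Here we construct elements of $\Afr$ which are annihilated by~$3$.

We take coefficients in the ring $\Z((y))((x))$ of iterated Laurent series, in which $1/(y-x)=\sum_{k\geq0}x^ky^{-k-1}$.
The coefficient of $x^ky^l$ in $f$ is denoted by $[x^ky^l]f$.
Put
\[
(z_0,z_1,z_2,z_3)=(-1,0,y,x),\qquad z_{ij}=z_i-z_j.
\]
The {\em Gaudin elements}~\cite{Ga} are $H_i=\sum_{j\neq i}t_{ij}/z_{ij}$ for $i=1,2,3$, that is,
\[
H_1=t_{01}-\frac{t_{12}}{y}-\frac{t_{13}}{x},\quad
H_2=\frac{t_{02}}{1+y}+\frac{t_{12}}{y}+\frac{t_{23}}{y-x},\quad
H_3=\frac{t_{03}}{1+x}+\frac{t_{13}}{x}-\frac{t_{23}}{y-x}.
\]
They satisfy
\begin{equation}\label{eq-Gaudin}
[H_i,H_j]=0,\qquad \partial_yH_3=\partial_xH_2.
\end{equation}
The second identity is immediate.
The first holds because, by~(\ref{eq-4T}),
\[
[H_i,H_j]=\sum_{k\neq i,j}[t_{ij},t_{jk}]
\left(\frac{1}{z_{ij}z_{jk}}-\frac{1}{z_{ij}z_{ik}}-\frac{1}{z_{ik}z_{jk}}\right),
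\]
and $z_{ik}=z_{ij}+z_{jk}$.

\begin{proposition}\label{prop-torsion}
Let $\ba=(a_1,a_2,a_3)$ be a triple of positive integers, and let $G=H_1^{a_1}H_2^{a_2}H_3^{a_3}$.
Then
\[
T_\ba=[x^{-1}y^{-3}]\,\tau(G^9H_3)
+3\,[x^{-1}y^{-4}]\,\tau\bigl(G^8(\partial_yG\cdot H_3-\partial_xG\cdot H_2)\bigr)
\]
is a primitive element of $\Afr$ of degree $9(a_1+a_2+a_3)+1$, and $3T_\ba=0$.
\end{proposition}

\begin{proof}
Since $G$ commutes with $H_3$, Lemma~\ref{lem-trace} gives
\[
\partial_y\tau(G^9H_3)=9\,\tau(G^8\cdot\partial_yG\cdot H_3)+\tau(G^9\,\partial_yH_3).
\]
The same formula holds with $x$ and $H_2$ in place of $y$ and $H_3$.
By~(\ref{eq-Gaudin}), we obtain
\[
\partial_y\tau(G^9H_3)-\partial_x\tau(G^9H_2)
=9\,\tau\bigl(G^8(\partial_yG\cdot H_3-\partial_xG\cdot H_2)\bigr).
\]
Compare the coefficients of $x^{-1}y^{-4}$.
An $x$-derivative contains no term in $x^{-1}$, so the left-hand side contributes $-3[x^{-1}y^{-3}]\tau(G^9H_3)$.
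This shows that $3T_\ba=0$.

Negative powers of $x$ come only from the letter $t_{13}$, and negative powers of $y$ come only from $t_{12}$ and $t_{23}$.
Hence every word occurring in $T_\ba$ contains $t_{13}$ and at least one of $t_{12},t_{23}$.
Its graph is therefore connected, and $T_\ba$ is primitive.
\end{proof}

\begin{remark}
The proof uses the fact that a closed $1$-form has constant residues in characteristic~$0$, whereas in characteristic $p$ a residue may be a nonconstant $p$th power.
This was suggested by the Lagrangian property of $p$-supports of $D$-modules coming from characteristic~$0$, conjectured by Kontsevich~\cite{K09} and proved by T.~Bitoun~\cite{Bi}.
No result of these papers is used below.
\end{remark}

\section{The Zassenhaus algebra}
To prove that some $T_\ba$ is nonzero, we evaluate it in a Lie algebra of characteristic~$3$.

\subsection{Definitions}
Let $\Bbbk=\FF_9(\Lambda)$, where $\Lambda$ is an indeterminate.
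The {\em Zassenhaus algebra} $\w$ is the Lie algebra over $\Bbbk$ with basis $e_u$ $(u\in\FF_9)$ and bracket
\[
[e_u,e_v]=(v-u)e_{u+v}.
\]
We define $\langle e_u,e_v\rangle$ to be $1$ if $u+v=0$, and $0$ otherwise.
This form is invariant, because $u+v+w=0$ implies $v-u=w-v$ in characteristic~$3$ (cf.~\cite{Fa}).
Its dual tensor is
\[
t_\w=\sum_{q\in\FF_9}e_q\otimes e_{-q}.
\]
The function
\[
\lambda:\FF_9\longrightarrow\Bbbk,\qquad\lambda(u)=u+\Lambda(u^3-u)
\]
is additive and injective.
Hence $De_u=\lambda(u)e_u$ defines a skew-symmetric derivation $D$ of $\w$ with simple spectrum.

Let $\g=\Bbbk d\oplus\w\oplus\Bbbk c$ be the double extension~\cite{MR} of $\w$ by $D$.
Thus $c$ is central, and
\[
[d,a]=Da,\qquad[a,b]=[a,b]_\w+\langle Da,b\rangle c\qquad(a,b\in\w).
\]
The form of $\w$ extends to an invariant form on $\g$, for which $c$ and $d$ are isotropic and orthogonal to $\w$, and $\langle c,d\rangle=1$.
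The dual tensor is $t=t_\w+c\otimes d+d\otimes c$.

Let $t_{ij}$ $(1\leq i<j\leq3)$ act on $\w^{\otimes3}$ through $t_\w$, and let $D_i$ be $D$ acting on the $i$th factor.
With a formal parameter $\e$, we put
\begin{equation}\label{eq-h}
h_i=D_i+\e V_i,\qquad V_i=\sum_{j\in\{1,2,3\}\setminus\{i\}}\frac{t_{ij}}{z_{ij}}\qquad(i=1,2,3).
\end{equation}
These operators commute, by the computation proving~(\ref{eq-Gaudin}) and the identity $[D_i+D_j,t_{ij}]=0$.
Their joint spectrum is simple at $\e=0$, so they are simultaneously diagonalizable over $\Bbbk(x,y)[[\e]]$.
The joint eigenvalues are indexed by $\bu=(u_1,u_2,u_3)\in\FF_9^3$, and have the form
\[
E_i(\bu)=\lambda(u_i)+\sum_{k\geq1}\e^kE_i^{(k)}(\bu).
\]
We set
\[
r(\bu)=[x^{-1}y^{-3}]E_3^{(4)}(\bu)\in\Bbbk.
\]

\subsection{Two lemmas}
Fix an ordering of the basis $\{c,d\}\cup\{e_u\}$ of $\g$.
Let $\ell_m:U(\g)\to\Bbbk$ be the coefficient of $c^m$ in the resulting Poincar\'e--Birkhoff--Witt basis.

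\begin{lemma}\label{lem-symbol}
Let $n$ be the degree of $T_\ba$. Then
\[
\ell_{n-4}(W_\g(T_\ba))=\sum_{\bu\in\FF_9^3}\lambda(u_1)^{9a_1}\lambda(u_2)^{9a_2}\lambda(u_3)^{9a_3}\,r(\bu).
\]
\end{lemma}

\begin{proof}
In characteristic $3$, only the first term in the definition of $T_\ba$ contributes.
Give $x$ and $y$ degree~$1$.
In the Gaudin elements, the coefficients of the letters $t_{12},t_{13},t_{23}$ are homogeneous of degree~$-1$, and the coefficient of $t_{0i}$ is $1$ plus terms of positive degree.
Hence each word in $[x^{-1}y^{-3}]G^9H_3$ has at most $n-4$ letters of the form $t_{0i}$.
The coefficients of the words with exactly $n-4$ such letters do not change if we replace $1/(1+x)$ and $1/(1+y)$ by~$1$.
The graphs of these words are connected and meet the Wilson loop, so~(\ref{eq-W}) applies to them.

On a product of at most $n-4$ basis vectors of $\g$, the functional $\ell_{n-4}$ vanishes unless the product is $c^{n-4}$.
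Therefore only the words just described contribute, and each letter $t_{0i}$ in them contributes only through the term $c\otimes d$ of $t$.
It follows that
\[
\ell_{n-4}(W_\g(T_\ba))=[x^{-1}y^{-3}]\,[\e^4]\,\tr\bigl(h_1^{9a_1}h_2^{9a_2}h_3^{9a_3+1}\bigr),
\]
where for the moment $h_i$ is defined on $\g^{\otimes3}$ by~(\ref{eq-h}), using $\ad d$ and $t$.

The filtration $\Bbbk c\subset\w\oplus\Bbbk c\subset\g$ of the adjoint representation has quotients $\Bbbk,\w,\Bbbk$, of which the first and the last are trivial.
On a tensor product of three such quotients whose $i$th factor is trivial, $h_i$ is zero.
Since all $a_i$ are positive and $\ad c=0$, the trace may thus be taken on $\w^{\otimes3}$, with the operators~(\ref{eq-h}).
Now the formula follows from $E_i(\bu)^9\equiv\lambda(u_i)^9\pmod{\e^9}$.
\end{proof}

The next lemma is the central computation of the paper.

\begin{lemma}\label{lem-residue}
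If $\mu\in\FF_9\setminus\FF_3$, then $r(\mu,\mu,1)\neq0$.
\end{lemma}

\begin{proof}
We write $E_i^{(k)}=E_i^{(k)}(\mu,\mu,1)$, and
\[
v_\bn=e_{\mu+n_1}\otimes e_{\mu+n_2}\otimes e_{1+n_3}\qquad(\bn=(n_1,n_2,n_3)\in\FF_9^3).
\]
A subscript $\bn$ on a vector denotes its coefficient at $v_\bn$.
Let $\psi=\sum_k\e^k\psi^{(k)}$ be the joint eigenvector such that $\psi^{(0)}=v_\bo$ and $\psi^{(k)}_\bo=0$ for $k\geq1$.
The eigenvalue equations read
\begin{equation}\label{eq-rec}
\lambda(n_i)\psi^{(k)}_\bn+(V_i\psi^{(k-1)})_\bn=\sum_{l=1}^kE_i^{(l)}\psi^{(k-l)}_\bn.
\end{equation}
For $\bn=\bo$ they say that $E_i^{(k)}=(V_i\psi^{(k-1)})_\bo$.
For $\bn\neq\bo$ they determine $\psi^{(k)}_\bn$, by using any $i$ with $n_i\neq0$.
In particular, all these quantities are polynomials in the $1/z_{ij}$.

\medskip
\noindent{\em Step 1: specialization at $\Lambda=\infty$.}
For $q\neq0$, the function $1/\lambda(q)$ is regular at $\Lambda=\infty$, and it vanishes there unless $q\in\FF_3$.
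By induction on $k$, it follows that $\psi^{(k)}$ and $E_i^{(k)}$ are regular at $\Lambda=\infty$, and that $\psi^{(k)}_\bn$ vanishes there unless $\bn\in\FF_3^3$.
Denote their values at $\Lambda=\infty$ by $\bar\psi^{(k)}$ and $\bar E_i^{(k)}$.
These values form the unique normalized solution of~(\ref{eq-rec}) with $\bn\in\FF_3^3$, with $\lambda(n_i)=n_i$, and with $t_\w$ replaced by
\begin{equation}\label{eq-Casimir}
e_0\otimes e_0-\tfrac12(e_1\otimes e_{-1}+e_{-1}\otimes e_1).
\end{equation}
(Note that $-\frac12=1$ in $\FF_3$.)
It suffices to prove that $[x^{-1}y^{-3}]\bar E_3^{(4)}\neq0$.

\medskip
\noindent{\em Step 2: a system in characteristic $0$.}
In this step $\mu$ is an indeterminate over $\Q$.
The relations $[e_p,e_q]=(q-p)e_{p+q}$ for $p,q\in\{-1,0,1\}$ define $\mathfrak{sl}_2$, and~(\ref{eq-Casimir}) is an invariant tensor.
Let $\mathfrak{sl}_2$ act by $e_q\cdot e_u=(u-q)e_{u+q}$ on the span of symbols $e_u$, where $u$ runs over $\mu+\Z$ or over $\Z$.
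Define $v_\bn$ as above for $\bn\in\Z^3$, and put $D_iv_\bn=n_iv_\bn$.
Then~(\ref{eq-h}) and~(\ref{eq-Casimir}) again give commuting operators $h_i$, whose matrices have finitely many nonzero entries in each row and column.

Take real numbers $c_1,c_2,c_3$ linearly independent over $\Q$.
Since $\sum c_iD_i$ has simple spectrum, the usual recursion gives a normalized eigenvector $\tilde\psi=\sum_k\e^k\tilde\psi^{(k)}$ of $\sum c_ih_i$ with $\tilde\psi^{(0)}=v_\bo$, and $\tilde\psi$ spans its eigenspace.
Hence it is a joint eigenvector of the $h_i$.
Together with its eigenvalues $\tilde E_i=\sum_k\e^k\tilde E_i^{(k)}$, it satisfies~(\ref{eq-rec}) with $\lambda(n_i)=n_i$.
In the same way, there is a left eigenvector $\tilde\psi^*$ with $\tilde\psi^*\tilde\psi=1$.
Differentiating the eigenvalue equations, we get
\[
\partial_y\tilde E_3=\tilde\psi^*(\partial_yh_3)\tilde\psi=\tilde\psi^*(\partial_xh_2)\tilde\psi=\partial_x\tilde E_2.
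\]
As we are in characteristic $0$, the coefficient of $x^{-1}y^{-4}$ in this identity gives
\begin{equation}\label{eq-zero}
[x^{-1}y^{-3}]\tilde E_3^{(4)}=0.
\end{equation}

If $\tilde\psi^{(k)}_\bn\neq0$, then $\bn$ is a sum of at most $k$ permutations of $(1,-1,0)$.
Moreover $-2\leq n_3\leq0$, because $e_1,e_0,e_{-1}$ span a submodule of the third factor.
Put $\bw=(3,-3,0)$.
For $k\leq3$, every such $\bn\neq\bo$ has a coordinate prime to $3$, except when $k=3$ and $\bn=\pm\bw$.
By~(\ref{eq-rec}), the $\tilde\psi^{(k)}_\bn$ with $k\leq3$ therefore have denominators prime to~$3$, with these two exceptions.

To find the exceptional coefficients, let $b_k^\pm$ be the coefficient of $\tilde\psi^{(k)}$ at $\bn=\pm(k,-k,0)$.
Equation~(\ref{eq-rec}) with $i=1$ becomes
\[
\pm k\,b_k^\pm=\frac{(\mu+k-2)(\mu-k+2)}{2z_{12}}\,b_{k-1}^\pm,\qquad b_0^\pm=1,
\]
and hence
\begin{equation}\label{eq-exceptional}
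\tilde\psi^{(3)}_{\pm\bw}=\pm\frac{(\mu^3-\mu)^2}{48\,z_{12}^3}.
\end{equation}

\medskip
\noindent{\em Step 3: comparison.}
Let $\chi$ be the vector obtained from $\tilde\psi^{(3)}$ by deleting the two terms~(\ref{eq-exceptional}).
By {\em reduction} we mean reducing both the coefficients and the indices $\bn$ modulo~$3$, and giving $\mu$ its value in $\FF_9$.
Add up the equations~(\ref{eq-rec}) for $\tilde\psi$ over each residue class of $\bn$ modulo~$3$.
For $k\leq2$, the results reduce to the equations for $\bar\psi$.
For $k=3$ the same is true for the nonzero classes, whose equations involve only the eigenvalue terms of orders $1$ and $2$.
Since $\chi$ has no term in the zero class, we conclude that $\bar\psi^{(3)}$ is the reduction of~$\chi$.

The only indices divisible by $3$ which can occur in $V_3\chi$ are $\bo$ and $\pm\bw$.
Hence $\bar E_3^{(4)}=(V_3\bar\psi^{(3)})_\bo$ is the reduction of
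\begin{equation}\label{eq-three}
(V_3\chi)_\bo+(V_3\chi)_\bw+(V_3\chi)_{-\bw}.
\end{equation}
The first term is $\tilde E_3^{(4)}$.
For the other two, we use~(\ref{eq-rec}) with $i=3$, $k=4$ and $\bn=\pm\bw$, which says that
\[
(V_3\tilde\psi^{(3)})_{\pm\bw}=\tilde E_3^{(1)}\tilde\psi^{(3)}_{\pm\bw},
\qquad\text{where}\quad\tilde E_3^{(1)}=\frac{\mu}{z_{31}}+\frac{\mu}{z_{32}}.
\]
The diagonal entry of $V_3$ at $\pm\bw$ is $(\mu\pm3)/z_{31}+(\mu\mp3)/z_{32}$.
Subtracting its contribution, we find
\[
(V_3\chi)_{\pm\bw}=\mp3\left(\frac1{z_{31}}-\frac1{z_{32}}\right)\tilde\psi^{(3)}_{\pm\bw}.
\]
By~(\ref{eq-exceptional}), the sum~(\ref{eq-three}) is thus equal to
\[
\tilde E_3^{(4)}+\frac{(\mu^3-\mu)^2}{8y^3}\left(\frac1x+\frac1{y-x}\right).
\]
Together with~(\ref{eq-zero}), this yields
\[
[x^{-1}y^{-3}]\bar E_3^{(4)}=-(\mu^3-\mu)^2,
\]
which is nonzero because $\mu\notin\FF_3$.
\end{proof}

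\section{Proof of Theorem~\ref{th-torsion}}
We prove a more precise statement, which is needed again in the next section.

\begin{proposition}\label{prop-key}
For every integer $j\geq0$, there are an integer $n$ with $9j+28\leq n\leq9j+217$ and an element $T\in\A_n$ such that $3T=0$ and the image of $T$ in $\oA$ is not decomposable.
\end{proposition}

\begin{proof}
The eight elements $\lambda(u)^9$ $(u\in\FF_9\setminus\{0\})$ are distinct and nonzero.
So the matrix $(\lambda(u)^{9a})$, where $a$ runs over any eight consecutive positive integers, is invertible.
By Lemma~\ref{lem-residue}, the function $r$ is not identically zero on $(\FF_9\setminus\{0\})^3$.
Hence Lemma~\ref{lem-symbol} shows that $W_\g(T_\ba)\neq0$ for some $\ba$ with
\[
j+1\leq a_1\leq j+8,\qquad1\leq a_2,a_3\leq8.
\]
In particular, $T_\ba$ is nonzero in $\Afr\otimes\FF_3$.
Its degree $n$ lies in the stated range, and $n\equiv1\pmod3$.

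Consider the convolution of the antipode of $\Afr\otimes\FF_3$ with the derivation that multiplies each homogeneous element by its degree.
Since the algebra is commutative, this operator annihilates the decomposable elements.
On the other hand, it sends the primitive element $T_\ba$ to $nT_\ba\neq0$.
Therefore $T_\ba$ is not decomposable in $\Afr\otimes\FF_3$.
The kernel of $\Afr_n\to\A_n$ consists of decomposable elements, so the image $T$ of $T_\ba$ in $\A_n$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th-torsion}$]
An element of an abelian group which is annihilated by $3$ and is not divisible by $3$ generates a direct summand $\Z/3$.
Thus the assertion on $\A^I_n$ follows from Proposition~\ref{prop-key}.
Now let $T\in\A_k$ be the element obtained for $j=0$, so that $k\leq217$.
For $n\geq219$, choose $Y\in\A_{n-k}$ which is not divisible by $3$.
Then $3TY=0$, and $TY$ is not divisible by $3$ because $\oA$ is a domain.
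\end{proof}

\section{Proof of Theorem~\ref{th-main}}
We now show that two torsion elements of different degrees force a relation in the Vassiliev filtration.

Write $R=\Z\K$.
This is a commutative ring, and $\F_1$ is its augmentation ideal.
Let $\Psi$ be the ring endomorphism of $R$ which sends each knot $K$ to $K\#K\#K$.
Then $\Psi(Y)\equiv Y^3\pmod{3R}$ for every $Y\in R$.

\begin{lemma}\label{lem-divide}
For every $k\geq0$, the following hold.
\begin{enumerate}
\item $\Psi(\F_{k+1})\subset\F_{k+1}$.
\item If $Y\in R$ and $3Y\in\F_{3k+1}$, then $Y\in3R+\F_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The knots with a given projection having $N$ crossings are parametrized by the cube $\{0,1\}^N$.
An invariant has degree $\leq k$ if and only if its restriction to every such cube is a polynomial of degree $\leq k$.

(1) Let $v$ have degree $\leq k$.
The restriction of $v\circ\Psi$ to a cube is the restriction of $v$ to a diagonal of a cube of three times the dimension.
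Hence $v\circ\Psi$ has degree $\leq k$.
Apply this to the projection $v:R\to R/\F_{k+1}$.

(2) It suffices to show that $v(Y)=0$ for every invariant $v$ of degree $\leq k$ with values in $\Z/3$.
Define a $\Z/9$-valued invariant by $\tilde v(K)=a^3$, where $a$ is any integer representing $v(K)$.
On a cube, $v$ is the reduction of an integral polynomial $f$ of degree $\leq k$, and $\tilde v$ is the reduction of $f^3$.
So $\tilde v$ has degree $\leq3k$, and its linear extension satisfies $3\tilde v(Y)=0$.
Since $\tilde v\equiv v\pmod3$, we get $v(Y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th-main}$]
Proposition~\ref{prop-key} with $j=0$ and $j=22$ gives elements $T_1,T_2$ of degrees $n_1\leq217<n_2\leq415$.
Their images $\xi_1,\xi_2$ in the unique factorization domain $\oA$ are irreducible and have different degrees, so they are coprime.
Put $M=n_1+9n_2\leq3952$.

It suffices to find $k\leq M$ such that $\ker\phi_k\not\subset3\A_k$.
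Indeed, $\bigoplus_n\ker\phi_n$ is an ideal, $\oA$ is a domain, and $\oA_{n-k}\neq0$ for $n\geq4000$.

Suppose, on the contrary, that $\ker\phi_k\subset3\A_k$ for all $k\leq M$.
Then inverting $\phi_k$ modulo $3$ gives surjections
\[
\sigma_k:\F_k\longrightarrow\oA_k,\qquad\ker\sigma_k=3\F_k+\F_{k+1}\qquad(k\leq M),
\]
which are compatible with products.

\begin{claim}\label{claim-P}
For $1\leq N\leq8n_2+1$, there are $P\in3+\F_1$ and $X_i\in\F_{n_i}$ $(i=1,2)$ such that
\[
\sigma_{n_i}(X_i)=\xi_i,\qquad PX_i\in\F_{n_i+N}.
\]
\end{claim}

For $N=1$, take $P=3$ and let $X_i$ represent $\phi_{n_i}(T_i)$.
Assume the claim for some $N\leq8n_2$, and put $\eta_i=\sigma_{n_i+N}(PX_i)$.
Applying $\sigma_{n_1+n_2+N}$ to $PX_1X_2$, we get $\eta_1\xi_2=\xi_1\eta_2$.
Since $\xi_1$ and $\xi_2$ are coprime, there is $Q\in\F_N$ such that $\eta_i=\sigma_N(Q)\xi_i$ for both $i$.
Hence there are $Y_i\in\F_{n_i+N}$ with
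\[
(P-Q)X_i\equiv3Y_i\pmod{\F_{n_i+N+1}}.
\]
Then $(P-Q)(X_i-Y_i)\in\F_{n_i+N+1}$, which proves Claim~\ref{claim-P} by induction.

From now on, $P,X_1,X_2$ are the elements obtained for $N=8n_2+1$.

\begin{claim}\label{claim-cube}
For $i=1,2$, we have $X_i^3\in3R+PR+\F_{3n_i+1}$.
\end{claim}

The computation is a standard one for rings with a lift of Frobenius (cf.~\cite[Section 2]{BhS}).
Write $\Psi(P)=P^3+3P'$ and $\Psi(X_i)=X_i^3+3X_i'$.
Then
\[
\Psi(PX_i)-(PX_i)^3=3\bigl(P'X_i^3+(P^3+3P')X_i'\bigr).
\]
The left-hand side lies in $\F_{9n_i+1}$, by Lemma~\ref{lem-divide}~(1).
So Lemma~\ref{lem-divide}~(2) gives $P'X_i^3\in3R+PR+\F_{3n_i+1}$.
The augmentation of $P'$ is $(3-27)/3=-8$, and hence $P'\in1+3R+\F_1$.
This proves Claim~\ref{claim-cube}.

Finally, consider the ring $S=R/PR$ with the induced filtration.
For $k\leq3n_2$, we have
\[
\F_k\cap(PR+\F_{k+1})=\ker\sigma_k.
\]
The inclusion $\supset$ holds because $P\in3+\F_1$.
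Conversely, if $Z$ belongs to the left-hand side, then $ZX_1\in\F_{n_1+k+1}$ by Claim~\ref{claim-P}.
Thus $\sigma_k(Z)\xi_1=0$, and so $\sigma_k(Z)=0$.
It follows that the associated graded ring of $S$ coincides with $\oA$ in degrees $\leq3n_2$.

By Claim~\ref{claim-cube}, there is $Z_i\in S$ such that $3Z_i$ has leading term $\xi_i^3$, of degree $3n_i$.
The leading terms of $3\in S$ and of $Z_i$ then have degrees adding up to at most $3n_i$.
Their product is nonzero since $\oA$ is a domain, and therefore it equals $\xi_i^3$.
So the leading term of $3\in S$ divides both $\xi_1^3$ and $\xi_2^3$.
But it has positive degree, because $3-P\in\F_1$.
This contradicts the coprimality of $\xi_1$ and $\xi_2$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor-weight}$]
Take $Z\in\ker\phi_n$ which is not divisible by $3$, and a homomorphism $W:\A_n\to\Z/3$ with $W(Z)\neq0$.
Any invariant $v$ of degree $\leq n$, with values in any abelian group, satisfies $v(\phi_n(Z))=0$.
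\end{proof}

\section{String links}
We end by transferring the results from knots to string links.

For $m\geq1$, let $\A_n(m)$ be the group of chord diagrams with $n$ chords on $m$ strands, modulo the 1T and 4T relations.
Let $\phi_n(m)$ be its natural surjection onto the $n$th graded quotient of the Vassiliev filtration of $m$-component string links.

\begin{proposition}
Let $m\geq1$.
The group $\A_n(m)$ has a direct summand $\Z/3$ for every $n\geq219$, and $\phi_n(m)$ is not injective for any $n\geq4000$.
\end{proposition}

\begin{proof}
Tying a local knot in the first strand of the trivial string link has a left inverse, given by deleting the other strands and closing the first.
Both operations preserve the Vassiliev filtration, and both have analogues for chord diagrams.
Hence $\phi_n$ is a direct summand of $\phi_n(m)$, and Theorems~\ref{th-main} and~\ref{th-torsion} apply.
\end{proof}

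\begin{proof}[Proof of Corollary~$\ref{cor-Ck}$]
Let $k$ be one of the degrees, given by Theorem~\ref{th-torsion}, for which $\A^I_k$ has an element of order~$3$.
If $\Phi_k$ is injective, then the group of $C_{k+1}$-equivalence classes of knots has an element of order~$3$.
The two operations in the preceding proof make this group a retract of the corresponding group of $m$-component string links.
\end{proof}

\end{document}
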